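\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs,cite,hyperref}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks[4]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\bn}{\mathbf{B}^n}
\newcommand{\snone}{\mathbf{S}^{n-1}}
\newcommand{\an}{\mathscr{A}_n}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\dv}{\operatorname{div}}
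\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}

\title{The hedgehog minimises every convex isotropic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimising harmonic map; hedgehog; convex integrand; majorisation; Dirac operator}
\subjclass[2020]{58E20, 49J10, 58J20}

\begin{document}

\begin{abstract}
Let $n\geq 2$. We show that $u_0(x)=x/|x|$ minimises $\int_{\mathbf{B}^n}w(|x|)F(\nabla u)\,{\rm d}x$ among all $W^{1,1}$-maps $\mathbf{B}^n\to\mathbf{S}^{n-1}$ with identity trace, for every convex integrand $F$ that depends only on the singular values and every positive nondecreasing weight $w$. We determine exactly when the minimiser is unique, and we prove a quadratic stability estimate. The minimality and uniqueness statements for $F=|\cdot|^p$, $1<p<n$, and $w\equiv1$ are a recent theorem of S.~Li [arXiv:2609.13979]. The proof combines a phase-field isoperimetric problem with the index of a deformed Dirac operator.
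\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$. We study unit vector fields on the unit ball $\bn\subset\R^n$ that agree with the outer normal on the boundary:
\begin{equation*}
\an:=\Big\{u\in W^{1,1}(\bn;\snone):\ u(x)=x\text{ on }\p\bn\text{ in the sense of trace}\Big\}.
\end{equation*}
No member of $\an$ is continuous on the closed ball. The most symmetric one is the hedgehog
\[
u_0(x):=\frac{x}{|x|}.
\]
For which energies is $u_0$ the cheapest element of $\an$?

Most work on this question concerns the $p$-energy $\int_{\bn}|\na u|^p\dd x$. For $p=2$, minimality is due to J\"ager--Kaul~\cite{JK} when $n\geq7$, to Brezis--Coron--Lieb~\cite{BCL} when $n=3$, and to Lin~\cite{Lin} for all $n\geq 3$. Coron--Gulliver~\cite{CG} settled the integer exponents $1\leq p\leq n-1$; see also Avellaneda--Lin~\cite{AL}. Hardt--Lin--Wang~\cite{HLW} treated $p\in\,]n-1,n[$, and Wang~\cite{Wang} and Hong~\cite{Hong} treated $2\leq p\leq n-2\sqrt{n-1}$. The remaining exponents were the subject of a question of Hardt~\cite[p.~29]{Hardt}. Li~\cite{Li} recently answered it by proving that $u_0$ is the unique minimiser for all $p\in\,]1,n[$. That proof averages a Jacobian estimate over random $(\lfloor p\rfloor+1)$-planes, and it uses the homogeneity of the integrand to separate the two factors in the average.

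Less is known for other energies. Bourgoin~\cite{Bou06} proved that $u_0$ minimises $\int w(|x|)|\na u|^p\dd x$ if $p=1$ and $w$ is differentiable and nondecreasing, or if $p\leq n-1$ is an integer and $w(r)=r^\beta$ with $\beta\geq0$. He also showed that minimality fails for some negative $\beta$; further weighted results are in~\cite{BouInd,Bou07}. In the plane, Irving--Van Vaerenbergh~\cite{IV} developed a ball-merging construction for convex functions of $|\na u|$. They proved that almost minimisers converge to $u_0$ as the integrand approaches the quadratic one. The companion problems for $\R^n$-valued maps, whose energies are quadratic in the gradient, have recently been solved as well: see \cite{CLWY,IN} for the Ginzburg--Landau vortex and \cite{DLLM} for the constraint map vortex.

We show that convexity and rotational invariance of the integrand are all that is needed. Call $F:\R^{n\times n}\to\R$ a \emph{convex isotropic integrand} if it is convex, $F(0)=0$, and
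\[
F(QAR)=F(A)\qquad\text{for all }A\in\R^{n\times n}\text{ and }Q,R\in O(n).
\]
Such an $F$ is even, hence nonnegative. Its \emph{profile} is the convex nondecreasing function
\[
\Phi(t):=F\big(\diag(t,\ldots,t,0)\big),\qquad t\geq0.
\]
Given also a weight $w$, put
\[
\E_{F,w}[u]:=\int_{\bn}w(|x|)\,F(\na u)\dd x\in[0,\infty].
\]

\begin{theorem}\label{thm: main}
Let $n\geq2$, let $F$ be a convex isotropic integrand with profile $\Phi$, and let $w:\,]0,1[\,\to\,]0,\infty[$ be nondecreasing.
\begin{enumerate}
\item[(i)] For every $u\in\an$,
\[
\E_{F,w}[u]\geq\E_{F,w}[u_0]=\alpha_{n-1}\int_0^1w(r)\,\Phi(1/r)\,r^{n-1}\dd r,
\]
where $\alpha_{n-1}$ is the area of $\snone$.
\item[(ii)] Suppose that $\E_{F,w}[u_0]<\infty$. Then $u_0$ is the only minimiser in $\an$ if and only if $\Phi(t)>0$ for all $t>1$.
\item[(iii)] For $w\equiv1$ and every $u\in\an$,
\[
\E_{F,1}[u]\geq\E_{F,1}[u_0]+\frac{\Phi'_+(1)}{236\,(n-1)}\int_{\bn}|x|^2\,|u-u_0|^2\dd x,
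\]
where $\Phi'_+$ is the right derivative.
\end{enumerate}
\end{theorem}

Taking $F(A)=|A|^p$ and $w\equiv1$ gives the theorem of~\cite{Li}, now with a remainder term. More generally, $u_0$ is the unique minimiser of $\int|x|^\beta|\na u|^p\dd x$ for all real $\beta\geq0$ and $1\leq p<n+\beta$. Theorem~\ref{thm: main} also covers $\int\varphi(|\na u|)\dd x$ for every convex nondecreasing $\varphi$, such as $\sqrt{1+t^2}$ or $t\log(1+t)$. No growth, smoothness or strict convexity is assumed, and $|\cdot|$ may be replaced by any orthogonally invariant matrix norm. Remark~\ref{rem: sharp} shows that the hypotheses of isotropy and of monotonicity of $w$ cannot be dropped.

Theorem~\ref{thm: main} rests on one inequality, in which no integrand appears. Let $|A|_1$ be the trace norm of $A$, that is, the sum of its singular values, and set
\[
\m_u:=\frac{|\na u|_1}{n-1},\qquad\text{so that}\qquad\m_{u_0}(x)=\frac1{|x|}.
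\]

\begin{theorem}\label{thm: major}
For every $u\in\an$, $a\in[0,1[$ and $\tau\geq0$,
\begin{equation}\label{eq: major}
\int_{\bn\setminus\B_a}(\m_u-\tau)_+\dd x\geq\int_{\bn\setminus\B_a}\Big(\frac1{|x|}-\tau\Big)_+\dd x.
\end{equation}
\end{theorem}

Thus $\m_u$ weakly majorises $\m_{u_0}$, in the sense of Hardy--Littlewood--P\'olya, on the ball and on every outer annulus.

Our method comes from scalar curvature geometry and is independent of~\cite{Li}. The following picture serves only as motivation. Fix a volume $v$ and a small $\gamma>0$. Among the sets $E$ of volume at most $v$ that enclose the singularities of $u$, minimise
\[
{\rm Per}(E)-\int_E\big(|\na u|_1+\gamma\big)\dd x.
\]
This is a $\mu$-bubble problem in the sense of Gromov~\cite{Gromov}. If the minimiser had volume less than $v$, then the mean curvature of $\p E$ would exceed $|\na u|_1$, while $u|_{\p E}$ has degree one. Mean curvature comparison theorems rule this out; see Gromov~\cite{Gromov} and Lott~\cite{Lott}, and for the trace norm Brendle~\cite{Brendle} and Wang--Wang--Xie--Zhu~\cite{WWXZ}. Hence $|E|=v$. Comparison with a tiny set then shows that $\int_E|\na u|_1\dd x$ is essentially at least ${\rm Per}(E)$, and the isoperimetric inequality gives the value attained by the hedgehog.

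In the actual proof, $E$ is replaced by a phase field of Modica--Mortola type~\cite{MM}. The comparison theorem is replaced by an index argument for a Dirac operator with a potential, in the manner of Callias~\cite{Callias}, Witten~\cite{Witten} and Cecchini--Zeidler~\cite{CZ}. The link between them is that a variation of the phase field yields exactly the quadratic form in the Weitzenb\"ock formula. As a result, we need no regularity theory and no approximation of $u$. Beyond standard facts on Sobolev spaces and Fredholm operators, we quote only the sharp Sobolev inequality of Federer--Fleming~\cite{FF} and Maz'ya:
\begin{equation}\label{eq: sobolev}
\int_{\R^n}|\na\sigma|\dd x\geq\alpha_{n-1}\left(\frac1{|\bn|}\int_{\R^n}|\sigma|^{\frac n{n-1}}\dd x\right)^{\frac{n-1}n}\qquad\text{for }\sigma\in W^{1,1}(\R^n).
\end{equation}

\medskip
\noindent
{\bf Organisation.} In \S\ref{sec: linear} we collect some facts on singular values, and \S\ref{sec: index} contains the index argument. Theorem~\ref{thm: major} is proved in \S\ref{sec: lower}. In \S\ref{sec: conclusion} we deduce Theorem~\ref{thm: main}, extend it to cylindrical hedgehogs, and discuss the hypotheses.

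\medskip
\noindent
{\bf Notation.} We write $\B_r$ for the open ball of radius $r$ about $0$ in $\R^n$, with $\B_0=\emptyset$, and $|E|$ for the Lebesgue measure of $E$. Also $t_\pm=\max\{\pm t,0\}$. The matrix $\na u$ has the entry $\p_ju^i$ in row $i$ and column $j$. For a matrix $A$, the Hilbert--Schmidt norm is $|A|$, and the singular values are $\lambda_1(A)\geq\cdots\geq\lambda_n(A)\geq0$. The singular value decomposition is written
\begin{equation}\label{eq: svd}
A=\sum_k\lambda_k\,\xi_k\otimes\eta_k,
\end{equation}
where $(\xi_k)$ and $(\eta_k)$ are orthonormal bases and $\xi\otimes\eta=\xi\eta^\top$.

Every $u\in\an$ is extended by $u_0$ outside $\bn$. The extension lies in $W^{1,1}_{\rm loc}(\R^n;\snone)$, and we put $h:=|\na u|_1$. Thus $h\in L^1_{\rm loc}(\R^n)$, and $h(x)=(n-1)/|x|$ for $|x|>1$. Integrals without a specified domain are over $\R^n$, and $\|\cdot\|$ is the norm of $L^2(\R^n)$.

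\section{A lemma on singular values}\label{sec: linear}

Since $|u|=1$, we have $u^\top\na u=0$ \textit{a.e.} The next lemma therefore applies to $A=\na u(x)$ and $\vartheta=u(x)$.

\begin{lemma}\label{lem: linear}
Let $A\in\R^{n\times n}$ and $\vartheta\in\snone$ satisfy $\vartheta^\top A=0$.
\begin{enumerate}
\item[(a)] For every convex isotropic integrand $F$ with profile $\Phi$,
\[
\Phi\Big(\frac{|A|_1}{n-1}\Big)\leq F(A)\leq\Phi\big(\lambda_1(A)\big).
\]
\item[(b)] One has $\operatorname{tr}A\leq|A|_1$ and $|A\vartheta|^2\leq2|A|_1\big(|A|_1-\operatorname{tr}A\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $A$ is singular, $F(A)=F(\diag(\lambda_1,\ldots,\lambda_{n-1},0))$. This value does not change when the first $n-1$ entries are permuted or their signs are changed. Averaging over the permutations gives the first inequality in (a). The second holds because $(\lambda_1,\ldots,\lambda_{n-1})$ is a convex combination of the points $(\pm\lambda_1,\ldots,\pm\lambda_1)$.

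For (b), the decomposition \eqref{eq: svd} gives
\[
|A|_1-\operatorname{tr}A=\sum_k\lambda_k(1-\xi_k\cdot\eta_k)=\frac12\sum_k\lambda_k|\eta_k-\xi_k|^2\geq0.
\]
Moreover $\xi_k\cdot\vartheta=0$ whenever $\lambda_k>0$. Hence
\[
|A\vartheta|^2=\sum_k\lambda_k^2\big((\eta_k-\xi_k)\cdot\vartheta\big)^2\leq|A|_1\sum_k\lambda_k|\eta_k-\xi_k|^2.\qedhere
\]
\end{proof}

For the hedgehog, $\na u_0=|x|^{-1}({\rm Id}-u_0\otimes u_0)$, and so
\begin{equation}\label{eq: F hedgehog}
F(\na u_0(x))=\Phi(1/|x|).
\end{equation}

\section{A lemma of index theory}\label{sec: index}

The topology of the boundary datum enters the proof only through the following statement.

\begin{proposition}\label{prop: obstruction}
Let $u\in\an$ and $h=|\na u|_1$. Let $0\leq\rho\in L^\infty(\R^n)\cap W^{1,1}_{\rm loc}(\R^n)$ satisfy $\rho-\kappa\in L^1(\R^n)$ for some constant $\kappa>0$. Let $g:\R^n\to\,]0,\infty[$ be bounded and measurable. Then the inequality
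\begin{equation}\label{eq: forbidden}
\int\Big\{|\na\zeta|^2+\big(\rho^2-\rho h-|\na\rho|\big)\zeta^2\Big\}\dd x\geq\int g\rho\,\zeta^2\dd x
\end{equation}
fails for some $\zeta\in C_c^\infty(\R^n)$.
\end{proposition}

We first set up the relevant operator. Let $\Lambda=\Lambda^{\rm ev}\oplus\Lambda^{\rm odd}$ be the exterior algebra of $\R^n$, with its standard inner product. Let $\varepsilon_i$ be exterior multiplication by the basis vector $e_i$, and let $\iota_i$ be its adjoint. The $\varepsilon_i$ anticommute with each other, as do the $\iota_i$, and $\varepsilon_i\iota_j+\iota_j\varepsilon_i=\delta_{ij}$. Put
\[
c_i:=\varepsilon_i-\iota_i,\qquad\hat c_i:=\varepsilon_i+\iota_i,\qquad c(v):=\sum_iv^ic_i,\qquad\hat c(v):=\sum_iv^i\hat c_i\quad(v\in\R^n).
\]
Then $c(v)$ is skew with square $-|v|^2$, and $\hat c(v)$ is symmetric with square $|v|^2$. Furthermore $c_i\hat c_j=-\hat c_jc_i$, so $c_i\hat c_j$ is symmetric.

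The operator $D:=\sum_ic_i\p_i$ has square $-\Delta$. It is self-adjoint on $L^2(\R^n;\Lambda)$ with domain $H^1$, and $\|D\psi\|=\|\na\psi\|$. For $V\in L^\infty(\R^n;\R^n)$, define
\[
D_V:=D+\hat c(V).
\]
This operator is also self-adjoint with domain $H^1$, and it exchanges even and odd forms.

Suppose in addition that $V\in W^{1,1}_{\rm loc}$, and let $\psi\in C_c^\infty(\R^n;\Lambda)$. Since $2\langle c_i\p_i\psi,\hat c_j\psi\rangle=-\p_i\langle c_i\hat c_j\psi,\psi\rangle$, integration by parts gives the Weitzenb\"ock formula
\begin{equation}\label{eq: weitzenbock}
\|D_V\psi\|^2=\int\Big\{|\na\psi|^2+|V|^2|\psi|^2+\sum_{i,j}\p_iV^j\,\langle c_i\hat c_j\psi,\psi\rangle\Big\}\dd x.
\end{equation}
Decompose $\na V(x)$ as in \eqref{eq: svd}. Then $\sum_{i,j}\p_iV^jc_i\hat c_j=\sum_k\lambda_k\,c(\eta_k)\hat c(\xi_k)$, and each $c(\eta_k)\hat c(\xi_k)$ is an isometry of $\Lambda$. Therefore
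\begin{equation}\label{eq: weitzenbock ineq}
\|D_V\psi\|^2\geq\int\Big\{|\na\psi|^2+\big(|V|^2-|\na V|_1\big)|\psi|^2\Big\}\dd x.
\end{equation}

The next lemma is an elementary case of the index theorems in~\cite{Callias,Witten}. We give the proof because our potentials are rough.

\begin{lemma}\label{lem: zero mode}
Let $V\in L^\infty(\R^n;\R^n)$, and assume that $V-\kappa u_0\in L^1(\R^n;\R^n)$ for some $\kappa>0$. Then $D_V\psi=0$ for some nonzero $\psi\in H^1(\R^n;\Lambda)$.
\end{lemma}

\begin{proof}
Write $D_V^+:H^1(\R^n;\Lambda^{\rm ev})\to L^2(\R^n;\Lambda^{\rm odd})$ for the restriction of $D_V$ to even forms. We show in two steps that it is Fredholm of index $1$, which implies the lemma.

\smallskip
\noindent
{\bf Step~1.} Consider the model potential $\na f$, where $f(x)=\kappa\sqrt{1+|x|^2}$. The Hessian $(f_{ij})$ is bounded and positive definite. By its symmetry,
\[
\sum_{i,j}f_{ij}\,c_i\hat c_j=2\sum_{i,j}f_{ij}\,\varepsilon_i\iota_j-\Delta f.
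\]
So \eqref{eq: weitzenbock} gives, for test forms and then by density for all $\psi\in H^1$,
\begin{align*}
\|D_{\na f}\psi\|^2&=\int\Big\{|\na\psi|^2+\big(|\na f|^2-\Delta f\big)|\psi|^2+2\sum_{i,j}f_{ij}\langle\iota_i\psi,\iota_j\psi\rangle\Big\}\dd x\\
&=\int\Big\{\sum_i|\p_i\psi+(\p_if)\psi|^2+2\sum_{i,j}f_{ij}\langle\iota_i\psi,\iota_j\psi\rangle\Big\}\dd x.
\end{align*}
By the second line, $D_{\na f}\psi=0$ exactly when $e^f\psi$ is constant and $\iota_i\psi=0$ for all $i$. The kernel of $D_{\na f}$ is thus spanned by the $0$-form $e^{-f}$.

Next, $|\na f|^2-\Delta f$ is bounded and tends to $\kappa^2$ at infinity. By the first line, there are $C,R>0$ such that
\[
\|\psi\|_{H^1}^2\leq C\big(\|D_{\na f}\psi\|^2+\|\psi\|^2_{L^2(\B_R)}\big).
\]
By Rellich's theorem, $D^+_{\na f}$ has closed range. By self-adjointness, the orthogonal complement of this range consists of the odd forms in the kernel of $D_{\na f}$, so it is trivial. Hence $D^+_{\na f}$ is Fredholm of index $1$.

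\smallskip
\noindent
{\bf Step~2.} Write $V-\na f=W_1+W_2$, where $W_1=V-\kappa u_0\in L^1\cap L^\infty$, and $W_2=\kappa u_0-\na f$ is bounded and tends to $0$ at infinity. By the H\"older and Sobolev inequalities,
\[
\|\hat c(W_1+W_2)\psi\|_{L^2(\R^n\setminus\B_R)}\leq C\Big(\|W_1\|_{L^{2n}(\R^n\setminus\B_R)}+\|W_2\|_{L^\infty(\R^n\setminus\B_R)}\Big)\|\psi\|_{H^1},
\]
and the bracket tends to $0$ as $R\to\infty$. Together with Rellich's theorem on $\B_R$, this shows that $\hat c(V-\na f):H^1\to L^2$ is compact. A compact perturbation does not change the index.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: obstruction}]
Suppose that \eqref{eq: forbidden} holds for all $\zeta\in C_c^\infty(\R^n)$. Take $V:=\rho u$. Both factors are bounded and in $W^{1,1}_{\rm loc}$, so the same is true of $V$, and
\[
|V|=\rho,\qquad|\na V|_1=|\rho\na u+u\otimes\na\rho|_1\leq\rho h+|\na\rho|.
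\]
We use \eqref{eq: weitzenbock ineq} and apply \eqref{eq: forbidden} to each component of $\psi\in C_c^\infty(\R^n;\Lambda)$. This gives
\begin{equation}\label{eq: coercive}
\|D_V\psi\|^2\geq\int g\rho\,|\psi|^2\dd x.
\end{equation}
Since $V$ and $g\rho$ are bounded, \eqref{eq: coercive} extends to all $\psi\in H^1$.

Now $V-\kappa u_0=(\rho-\kappa)u+\kappa(u-u_0)\in L^1$. By Lemma~\ref{lem: zero mode}, there is a nonzero $\psi\in H^1$ with $D_V\psi=0$. From \eqref{eq: coercive} we get $\rho\psi=0$ \textit{a.e.} Hence $D\psi=0$, and so $\na\psi=0$. A constant in $L^2(\R^n)$ vanishes, which is a contradiction.
\end{proof}

\section{Trace-norm lower bound for the gradient}\label{sec: lower}

We now find, for each prescribed volume, a diffuse set on which $h$ has asymptotically at least as much mass as $|\na u_0|_1$ has on a concentric annulus of that volume.

\begin{proposition}\label{prop: diffuse}
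Let $u\in\an$, $h=|\na u|_1$ and $0\leq a<b<\infty$. For all small $\e>0$ there are measurable functions $\sigma_\e:\R^n\to[0,1]$ such that
\begin{equation}\label{eq: diffuse}
\int_{\R^n\setminus\B_a}\sigma_\e\dd x=|\B_b\setminus\B_a|,\qquad\liminf_{\e\searrow0}\int_{\R^n\setminus\B_a}h\,\sigma_\e\dd x\geq\alpha_{n-1}\big(b^{n-1}-a^{n-1}\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $g_\e(x):=\e e^{-|x|^2}$, and consider the class
\[
\K:=\Big\{\theta\in H^1(\R^n):\ 0\leq\theta\leq\frac\pi2,\quad\theta=\frac\pi2\text{ a.e. on }\B_a,\quad\int\sin^2\theta\dd x\leq|\B_b|\Big\}.
\]
For $\theta\in\K$ write $\sigma=\sin^2\theta$, and define
\[
\PP_\e[\theta]:=\int\Big\{\e|\na\theta|^2+\frac{\sigma(1-\sigma)}\e\Big\}\dd x,\qquad\J_\e[\theta]:=\PP_\e[\theta]-\int_{\R^n\setminus\B_a}(h+g_\e)\,\sigma\dd x.
\]
We shall use twice the pointwise inequality
\begin{equation}\label{eq: MM}
\e|\na\theta|^2+\frac{\sigma(1-\sigma)}\e\geq2\sin\theta\cos\theta\,|\na\theta|=|\na\sigma|.
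\end{equation}
The argument has five steps.

\smallskip
\noindent
{\bf Step~1.} We construct a competitor. Let $q$ solve $q'=-(\sqrt\e+\sin q\cos q)$ with $q(0)=\pi/2$. It reaches $0$ at a time $L\leq2/\sqrt\e$. Set $q=\pi/2$ on $]-\infty,0]$ and $q=0$ on $[L,\infty[$. Then
\[
\int_0^L\big(q'^2+\sin^2q\cos^2q\big)\dd t\leq2\int_0^Lq'^2\dd t=2\int_0^{\pi/2}\big(\sqrt\e+\sin q\cos q\big)\dd q=1+\pi\sqrt\e.
\]
The function $\theta^*(x):=q\big((|x|-a)/\e\big)$ vanishes outside $\B_{a+2\sqrt\e}$. For small $\e$ it therefore belongs to $\K$, and
\begin{equation}\label{eq: competitor}
\inf_\K\J_\e\leq\PP_\e[\theta^*]\leq\alpha_{n-1}(a+2\sqrt\e)^{n-1}(1+\pi\sqrt\e)=\alpha_{n-1}a^{n-1}+o(1).
\end{equation}

\smallskip
\noindent
{\bf Step~2.} The infimum is attained. Indeed, for $\e\leq1$ and $\theta\in\K$,
\begin{equation}\label{eq: bulk bound}
\int(h+g_\e)\,\sigma\dd x\leq\int_{\bn}h\dd x+n|\B_b|.
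\end{equation}
Also $\theta\leq\frac\pi2\sin\theta$. A minimising sequence $(\theta_j)$ is thus bounded in $H^1$, and a subsequence converges weakly in $H^1$ and \textit{a.e.} to some $\theta$. By Fatou's lemma and weak lower semicontinuity, $\theta\in\K$ and $\PP_\e[\theta]\leq\liminf_j\PP_\e[\theta_j]$.

The second term of $\J_\e$ converges along this subsequence. On each ball $\B_R$ this follows from dominated convergence. For $R>1$, the contribution of $\R^n\setminus\B_R$ is at most $|\B_b|\sup_{|x|\geq R}(h+g_\e)$, which tends to $0$ as $R\to\infty$.

From now on $\theta=\theta_\e$ is a minimiser, and $\sigma=\sigma_\e:=\sin^2\theta_\e$.

\smallskip
\noindent
{\bf Step~3.} We introduce a variation that enlarges the phase. Fix $\zeta\in C_c^\infty(\R^n)$. For $t>0$ so small that $t\sup|\zeta|<\pi/2$, define $\widetilde\theta\in[0,\pi/2]$ by
\[
\cos\widetilde\theta=\cos\theta\,\cos(t\zeta).
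\]
Then $\widetilde\theta=\pi/2$ on $\B_a$, $\widetilde\theta=\theta$ outside $\supp\zeta$, and
\begin{equation}\label{eq: sigma tilde}
\widetilde\sigma:=\sin^2\widetilde\theta=\sin^2\theta+\cos^2\theta\,\sin^2(t\zeta)=\sigma+(1-\sigma)\sin^2(t\zeta).
\end{equation}
The function $(y,z)\mapsto\arccos(\cos y\cos z)$ is Lipschitz, being the spherical distance from $(1,0,0)$ to the point $(\cos y\cos z,\sin y\cos z,\sin z)$. Hence $\widetilde\theta\in H^1(\R^n)$. Differentiating its defining relation gives
\[
\sin\widetilde\theta\,\na\widetilde\theta=\sin\theta\,\big(\cos(t\zeta)\na\theta\big)+\cos\theta\,\sin(t\zeta)\,\big(t\na\zeta\big).
\]
By the Cauchy--Schwarz inequality and \eqref{eq: sigma tilde},
\begin{equation}\label{eq: gradient tilde}
|\na\widetilde\theta|^2\leq\cos^2(t\zeta)\,|\na\theta|^2+t^2|\na\zeta|^2
\end{equation}
\textit{a.e.} on $\{\widetilde\theta>0\}$. The same holds \textit{a.e.} on $\{\widetilde\theta=0\}$, where $\na\widetilde\theta$ vanishes \textit{a.e.}

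By concavity, $\widetilde\sigma(1-\widetilde\sigma)\leq\sigma(1-\sigma)+(1-2\sigma)(\widetilde\sigma-\sigma)$. We combine this with \eqref{eq: sigma tilde} and \eqref{eq: gradient tilde}, and recall that $1-\sigma=0$ on $\B_a$. In terms of
\[
\rho:=\frac{1-\sigma}\e,
\]
the result is
\begin{align}
\frac{\J_\e[\widetilde\theta]-\J_\e[\theta]}\e
&\leq\int\Big\{t^2|\na\zeta|^2+\sin^2(t\zeta)\Big[\frac{(1-2\sigma)(1-\sigma)}{\e^2}-|\na\theta|^2-\rho(h+g_\e)\Big]\Big\}\dd x\nonumber\\
&\leq\int\Big\{t^2|\na\zeta|^2+\sin^2(t\zeta)\Big[\rho^2-|\na\rho|-\rho(h+g_\e)\Big]\Big\}\dd x.\label{eq: variation}
\end{align}
In the second line we used $(1-2\sigma)(1-\sigma)=(1-\sigma)^2-\sigma(1-\sigma)$, together with \eqref{eq: MM} divided by $\e$.

\smallskip
\noindent
{\bf Step~4.} We claim that the volume constraint is saturated:
\begin{equation}\label{eq: saturated}
\int\sigma_\e\dd x=|\B_b|.
\end{equation}
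Suppose not. By \eqref{eq: sigma tilde}, for each $\zeta\in C_c^\infty(\R^n)$ we then have $\widetilde\theta\in\K$ for all small $t$. So the left-hand side of \eqref{eq: variation} is nonnegative. The last square bracket is locally integrable. Dividing by $t^2$ and letting $t\searrow0$, we obtain \eqref{eq: forbidden} with $g=g_\e$, for every $\zeta$.

On the other hand, $\rho$ is nonnegative, bounded and in $W^{1,1}_{\rm loc}$, and $\rho-1/\e=-\sigma/\e\in L^1$. This contradicts Proposition~\ref{prop: obstruction}, and \eqref{eq: saturated} follows. Since $\sigma_\e=1$ on $\B_a$, this also proves the first assertion in \eqref{eq: diffuse}.

\smallskip
\noindent
{\bf Step~5.} By \eqref{eq: competitor} and $\int g_\e\dd x=O(\e)$,
\begin{equation}\label{eq: perimeter upper}
\PP_\e[\theta_\e]\leq\int_{\R^n\setminus\B_a}h\,\sigma_\e\dd x+\alpha_{n-1}a^{n-1}+o(1).
\end{equation}
The right-hand side is bounded as $\e\searrow0$, by \eqref{eq: bulk bound}. Consequently $\int\sigma_\e(1-\sigma_\e)\dd x=O(\e)$. Since $0\leq\sigma_\e\leq1$ and $n/(n-1)\leq2$, it follows from \eqref{eq: saturated} that
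\[
\int\sigma_\e^{\frac n{n-1}}\dd x\geq\int\sigma_\e^2\dd x=|\B_b|-O(\e).
\]
By \eqref{eq: MM} we have $\sigma_\e\in W^{1,1}(\R^n)$, and the Sobolev inequality \eqref{eq: sobolev} gives
\[
\PP_\e[\theta_\e]\geq\int|\na\sigma_\e|\dd x\geq\alpha_{n-1}b^{n-1}-o(1).
\]
Together with \eqref{eq: perimeter upper}, this proves the second assertion in \eqref{eq: diffuse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: major}]
By monotone convergence we may assume that $\tau>0$. Put $b:=1/\tau$. If $b\leq a$, the right-hand side of \eqref{eq: major} vanishes and there is nothing to prove. Otherwise, take $\sigma_\e$ from Proposition~\ref{prop: diffuse}. Since $(\m_u-\tau)_+\geq(\m_u-\tau)\sigma_\e$, letting $\e\searrow0$ gives
\begin{align*}
\int_{\R^n\setminus\B_a}(\m_u-\tau)_+\dd x&\geq\frac{\alpha_{n-1}}{n-1}\big(b^{n-1}-a^{n-1}\big)-\tau|\B_b\setminus\B_a|\\
&=\int_{\B_b\setminus\B_a}\Big(\frac1{|x|}-\tau\Big)\dd x=\int_{\R^n\setminus\B_a}\Big(\frac1{|x|}-\tau\Big)_+\dd x.
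\end{align*}
On $\R^n\setminus\bn$ the first and last integrands coincide and are integrable. Subtracting this common part yields \eqref{eq: major}.
\end{proof}

\section{Conclusion}\label{sec: conclusion}

Throughout \S\S\ref{subsec: min}--\ref{subsec: unique}, $F$, $\Phi$ and $w$ are as in Theorem~\ref{thm: main}, and $u\in\an$.

\subsection{Minimality}\label{subsec: min}

Let $\mu$ be the Radon measure on $[0,\infty[$ with $\mu([0,\tau])=\Phi'_+(\tau)$. Let $\nu$ be the Radon measure on $[0,1[$ with $\nu([0,r[)=w(r-)$ for $0<r<1$. Then
\begin{equation}\label{eq: layers}
\Phi(t)=\int_{[0,\infty[}(t-\tau)_+\dd\mu(\tau),\qquad w(|x|)=\int_{[0,1[}{\bf 1}_{\{|x|>a\}}\dd\nu(a)\quad\text{for a.e. }x\in\bn.
\end{equation}
Denote the deficit in \eqref{eq: major} by
\[
\D(a,\tau):=\int_{\bn\setminus\B_a}\Big\{(\m_u-\tau)_+-\Big(\frac1{|x|}-\tau\Big)_+\Big\}\dd x.
\]
It is continuous on $[0,1[\,\times[0,\infty[$ by dominated convergence, and nonnegative by Theorem~\ref{thm: major}. Lemma~\ref{lem: linear}(a), \eqref{eq: F hedgehog}, \eqref{eq: layers} and Tonelli's theorem give
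\begin{equation}\label{eq: master}
\E_{F,w}[u]\geq\int_{\bn}w(|x|)\,\Phi(\m_u)\dd x=\E_{F,w}[u_0]+\iint\D(a,\tau)\dd\mu(\tau)\dd\nu(a).
\end{equation}
This proves Theorem~\ref{thm: main}(i).

\subsection{Stability}\label{subsec: stability}

As in the null-Lagrangian arguments of~\cite{Lin,AL}, we compare with the divergence. Set
\[
\df:=h-\dv u\geq0,\qquad\delta[u]:=\int_{\bn}\df\dd x.
\]
By the boundary condition, $\int_{\bn}\dv u\dd x=\alpha_{n-1}=(n-1)\int_{\bn}|x|^{-1}\dd x$. Since $1/|x|\geq1$ in $\bn$, we deduce that
\begin{equation}\label{eq: D vs delta}
\D(0,\tau)\geq\int_{\bn}\Big(\m_u-\frac1{|x|}\Big)\dd x=\frac{\delta[u]}{n-1}\qquad\text{for }0\leq\tau\leq1.
\end{equation}

\begin{lemma}\label{lem: stability}
Every $u\in\an$ satisfies $\int_{\bn}|x|^2|u-u_0|^2\dd x\leq236\,\delta[u]$.
\end{lemma}

\begin{proof}
Write $A=\na u$, $s:=x\cdot u$ and $y:=x-su$. Then $|y|^2=|x|^2-s^2$, and $\na s=u+A^\top y$ because $A^\top u=0$. On $\p\bn$ we have $s=1$ and $y=0$. By Lemma~\ref{lem: linear}(b),
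\begin{equation}\label{eq: Au}
|y\cdot Au|\leq|y|\sqrt{2h\df}.
\end{equation}

\smallskip
\noindent
{\bf Step~1.} We have $u\cdot\na s=1+y\cdot Au$ and $u\cdot\na|y|^2=-2s\,y\cdot Au$. The vector field $(2+s)|y|^2u$ lies in $W^{1,1}_0(\bn;\R^n)$, so its divergence has integral zero. Substituting $\dv u=h-\df$, we find
\[
\int_{\bn}\Big\{(2+s)|y|^2h+|y|^2\Big\}\dd x=\int_{\bn}\Big\{(2+s)|y|^2\df+\big(2s(2+s)-|y|^2\big)\,y\cdot Au\Big\}\dd x.
\]
Here $1\leq2+s\leq3$, $|y|\leq1$ and $\big|2s(2+s)-|y|^2\big|\leq6$. By \eqref{eq: Au}, $6|y\cdot Au|\leq\frac12|y|^2h+36\,\df$. Hence
\begin{equation}\label{eq: y bound}
\int_{\bn}\Big(1+\frac h2\Big)|y|^2\dd x\leq39\,\delta[u].
\end{equation}

\smallskip
\noindent
{\bf Step~2.} The vector field $s_-^2\,x$ also lies in $W^{1,1}_0(\bn;\R^n)$. Its divergence is $(n+2)s_-^2-2s_-\,y\cdot Ax$. By \eqref{eq: Au},
\[
|y\cdot Ax|\leq|y\cdot Ay|+|y\cdot Au|\leq\frac32|y|^2h+\df.
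\]
Since $n+2\geq4$ and $s_-\leq1$, it follows that
\begin{equation}\label{eq: s bound}
4\int_{\bn}s_-^2\dd x\leq3\int_{\bn}|y|^2h\dd x+2\,\delta[u].
\end{equation}

\smallskip
\noindent
{\bf Step~3.} We have $|x|^2|u-u_0|^2=2|x|^2-2|x|s$. This is at most $2|y|^2$ if $s\geq0$, and at most $4|x|^2=4|y|^2+4s_-^2$ if $s<0$. By \eqref{eq: s bound} and \eqref{eq: y bound},
\[
\int_{\bn}|x|^2|u-u_0|^2\dd x\leq\int_{\bn}(4+3h)|y|^2\dd x+2\,\delta[u]\leq(6\cdot39+2)\,\delta[u].\qedhere
\]
\end{proof}

When $w\equiv1$, the measure $\nu$ is the unit mass at $0$. Since $\mu([0,1])=\Phi'_+(1)$, Theorem~\ref{thm: main}(iii) follows from \eqref{eq: master}, \eqref{eq: D vs delta} and Lemma~\ref{lem: stability}.

\subsection{Uniqueness}\label{subsec: unique}

Assume that $\E_{F,w}[u_0]<\infty$. There are two cases.

\smallskip
\noindent
{\bf Case~1: $\Phi(t)>0$ for all $t>1$.} Let $u$ be a minimiser. By \eqref{eq: master}, the continuous nonnegative function $\D$ vanishes on $\supp\nu\times\supp\mu$. Since $w>0$, we have $0\in\supp\nu$. By \eqref{eq: layers} and the assumption on $\Phi$, the measure $\mu$ is nonzero and $\tau_0:=\min\supp\mu\leq1$. Thus $\D(0,\tau_0)=0$. Now \eqref{eq: D vs delta} gives $\delta[u]=0$, and Lemma~\ref{lem: stability} gives $u=u_0$.

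\smallskip
\noindent
{\bf Case~2: $\Phi(t_0)=0$ for some $t_0>1$.} On the annulus $U=\{1/t_0<|x|<1\}$ we have $\lambda_1(\na u_0)<t_0$. Let $u\neq u_0$ be a sphere-valued perturbation of $u_0$, supported in a fixed compact subset of $U$ and small in $C^1$. Then $\lambda_1(\na u)<t_0$ on $U$ as well. By Lemma~\ref{lem: linear}(a), $F(\na u)=0=F(\na u_0)$ on $U$. So $u$ is another minimiser.

\smallskip
This proves (ii) and completes the proof of Theorem~\ref{thm: main}.\qed

\subsection{An extension and some remarks}

Slicing gives the corresponding result for the cylindrical hedgehog, which Coron--Gulliver~\cite{CG} studied for integer powers.

\begin{corollary}
Let $N\geq n\geq2$, let $\Omega\subset\R^n\times\R^{N-n}$ be a bounded Lipschitz domain, and put $v_0(x,z):=x/|x|$. Let $G:\R^{n\times N}\to\R$ be convex, with $G(0)=0$ and $G(QAR)=G(A)$ for all $Q\in O(n)$ and $R\in O(N)$. If $v\in W^{1,1}(\Omega;\snone)$ has the same trace as $v_0$, then
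\[
\int_\Omega G(\na v)\dd x\dd z\geq\int_\Omega G(\na v_0)\dd x\dd z.
\]
\end{corollary}

\begin{proof}
Write matrices in block form $(A,A')$ with $A\in\R^{n\times n}$. Since $G(A,A')=G(A,-A')$, convexity gives $G(A,A')\geq G(A,0)=:F(A)$. This $F$ is a convex isotropic integrand.

Extend $v$ by $v_0$. For \textit{a.e.} $z$, the map $v(\cdot,z)$ lies in $W^{1,1}_{\rm loc}(\R^n;\snone)$ and equals $u_0$ outside the bounded slice $\Omega_z=\{x:(x,z)\in\Omega\}$. Apply Theorem~\ref{thm: major} with $a=0$, rescaled to a ball containing $\overline{\Omega_z}$. Subtracting the common finite integral over the rest of that ball, we get
\[
\int_{\Omega_z}\big(\m_{v(\cdot,z)}-\tau\big)_+\dd x\geq\int_{\Omega_z}\Big(\frac1{|x|}-\tau\Big)_+\dd x\qquad\text{for all }\tau\geq0.
\]
Integrate with respect to $\mu$ and $z$, and use \eqref{eq: layers}, \eqref{eq: F hedgehog} and Lemma~\ref{lem: linear}(a).
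\end{proof}

\begin{remark}\label{rem: sharp}
We comment on the sharpness of Theorem~\ref{thm: main}.

\smallskip
(a) \emph{Weights.} Among the weights $w(r)=r^\beta$ with $\beta>1-n$, statement (i) holds for every $F$ if and only if $\beta\geq0$. To see the failure for $1-n<\beta<0$, take $F(A)=\big(|A|_1/(n-1)-4\big)_+$ and $u(x)=u_0(x-\chi(x)z)$. Here $\chi\in C_c^\infty(\bn)$ equals $1$ on $\B_{1/2}$, and $z\neq0$ is small. Then $\m_u<4$ outside $\B_{1/2}$, so
\[
\E_{F,w}[u]=\int|x|^\beta\Big(\frac1{|x-z|}-4\Big)_+\dd x<\int|x|^\beta\Big(\frac1{|x|}-4\Big)_+\dd x=\E_{F,w}[u_0].
\]
The strict inequality follows from the layer-cake formula, because $\int_{z+\B_r}|x|^\beta\dd x<\int_{\B_r}|x|^\beta\dd x$ for every $r>0$.

\smallskip
(b) \emph{Isotropy.} For $n\geq3$ and the convex integrand $F(A)=|Ae_1|^2$, the hedgehog is not even a critical point. The Euler--Lagrange equation would make $\p_1^2u_0$ parallel to $u_0$, and hence $|\p_1u_0|$ independent of $x^1$, which it is not.

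\smallskip
(c) \emph{The exponent in} (iii). For the $p$-energy with $1\leq p<n$, consider $(u_0+t\phi)/|u_0+t\phi|$, where $\phi\in C_c^\infty(\bn\setminus\{0\};\R^n)$ is nonzero and orthogonal to $u_0$. The energy deficit is $O(t^2)$, while the distance to $u_0$ is comparable to $|t|$. So the deficit cannot control a lower power of the distance. We do not claim that the constant or the weight $|x|^2$ in (iii) is optimal.
\end{remark}

\end{document}
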